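\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym,theorem}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\W{\mathbb{W}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\mbK{\mathbb{K}}
\def\bK{{\bf K}}
\def\x{\boldsymbol{x}}
\def\y{\boldsymbol{y}}
\def\z{\boldsymbol{z}}
\def\X{\boldsymbol{X}}
\def\Y{\boldsymbol{Y}}
\def\1{{\bf 1}}
\def\mM{\mathfrak{M}}
\def\mX{\mathfrak{X}}
\def\cK{{\cal K}}
\def\cL{{\cal L}}
\def\dist{{\sf d}}
\def\eps{\varepsilon}

\theorembodyfont{\itshape}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\qed}{\hbox{\rule[-2pt]{3pt}{6pt}}\vskip 0.3cm}
\newcommand{\pf}{\noindent{\it Proof.} \,}

\begin{document}

\title{\bf Well-Posedness and Relaxation of Infinite Systems of Repelling Squared Bessel Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
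We study infinitely many squared Bessel processes with logarithmic repulsion, for every inverse temperature $\beta>0$ and every index $\nu>-1$. The case $\beta=2$ is the noncolliding process of Katori and Tanemura. We prove that the stochastic differential equations have a solution from a configuration $(x_i)$ if and only if $\sum_i(1+x_i)^{-1}<\infty$. The solution is strong, and it is pathwise unique with no growth or rigidity assumption on the paths. For $\beta=2$ it is determinantal, multiple initial points being allowed. From every infinite configuration with a solution, the process converges in the long-term limit, after an explicit dilatation, to one stationary process. Its one-time law is the hard-edge limit of the $\beta$-Laguerre ensemble, and for $\beta=2$ it has the extended Bessel kernel. Without dilatation there is a nonempty limit if and only if the initial number of particles in $[0,L]$ is asymptotic to a positive multiple of $\sqrt{L}$. We also determine all stationary measures with infinitely many particles.
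\end{abstract}

\section{Introduction}

Denote by $\mM^+$ the set of locally finite point configurations on $\R_+=[0,\infty)$, with the vague topology. Points may be multiple. We list the points of $\xi=\sum_i\delta_{x_i}\in\mM^+$ in nondecreasing order, and complete the list by $\infty$'s if it is finite. This identifies $\mM^+$ with
$$
\W=\Big\{\x=(x_i)_{i\ge1}:\ 0\le x_1\le x_2\le\cdots\le\infty,\ \lim_{i\to\infty}x_i=\infty\Big\}.
$$
Fix $\beta>0$ and $\nu>-1$, and put $\kappa=\beta(\nu+1)$. Our subject is the process $\Xi(t)=\sum_i\delta_{X_i(t)}$ governed by the stochastic differential equations (SDEs)
\begin{equation}
dX_i(t)=2\sqrt{X_i(t)}\,dB_i(t)+\kappa\,dt
+2\beta\sum_{j:j\ne i}\frac{X_i(t)}{X_i(t)-X_j(t)}\,dt,\quad i=1,2,\dots,
\label{eqn:SDE}
\end{equation}
where the $B_i$ are independent standard Brownian motions (BMs). For $\beta=2$ and finitely many particles, these are squared Bessel processes of index $\nu$ conditioned not to collide \cite{KO01,KT11a}. The following is known about the infinite system and its relatives.

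\begin{description}
\item{(i)} \quad
For $\beta=2$, Katori and Tanemura \cite{KT11a} constructed a determinantal process as a limit of finite systems, in the sense of finite dimensional distributions. They assume that $\xi$ is simple, that $\sum_{x_i>0}x_i^{-\alpha}<\infty$ for some $\alpha<1$, and that $\sum_{j\ne i}|x_i-x_j|^{-1}$ decays like a power of $x_i$. They proved relaxation to the process with the extended Bessel kernel from one configuration, the squared zeros of $J_\nu$, and left open how robust this is under changes of the initial configuration. In \cite{KT11b} they treated configurations with a bounded number of points in each interval $[k^\gamma,(k+1)^\gamma]$, $1<\gamma<2$, and proved that the equilibrium process is Markovian.

\item{(ii)} \quad
For $\beta=2$ and $\nu\ge1$, Honda and Osada \cite{HO15} solved infinite-dimensional SDEs associated with the Bessel point process. The theory of Osada and Tanemura \cite{OT16,OT20} gives the strong Markov property, strong solutions, and pathwise uniqueness within a class of solutions tied to equilibrium. These results concern almost every initial configuration under the equilibrium measure.

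\item{(iii)} \quad
For the Dyson model on $\R$ with $\beta\ge1$, Tsai \cite{Tsa16} used monotonicity to prove strong existence and pathwise uniqueness in a class of paths close to a lattice. Recently Assiotis and Li \cite{AL26} constructed the $\beta=2$ Dyson model under essentially optimal conditions, in the sense of finite dimensional distributions. They obtained path continuity and the Markov property under further hypotheses, and relaxation after rescaling from symmetric configurations with a power-law counting function. They mention the Bessel case as a future direction. For a different SDE, whose equilibrium consists of the inverse Bessel points, Assiotis and Mirsajjadi \cite{AM24} proved existence under an optimal summability condition and convergence to equilibrium, and showed that uniqueness fails.
\end{description}

The sum in (\ref{eqn:SDE}) can converge only if
\begin{equation}
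\sum_i\frac1{1+x_i}<\infty .
\label{eqn:C}
\end{equation}
We first show that (\ref{eqn:C}) is necessary and sufficient for a solution from $\x$ to exist, and that the solution is then unique among all $\W$-valued processes for which (\ref{eqn:SDE}) makes sense (Theorem \ref{thm:SDE}). For $\beta=2$ it is determinantal under (\ref{eqn:C}) alone (Theorem \ref{thm:Det}). This gives the exact range of validity of the construction in \cite[Theorem 2.2]{KT11a}.

We then turn to relaxation. To a configuration $\x$ and a time $t$ we attach a scale $a(\x,t)$ and an effective number of particles $n(\x,t)$. Whenever the latter diverges, the process dilated by $a(\x,t)^2$ converges to a stationary process which depends only on $\beta$ and $\nu$ (Theorem \ref{thm:Univ}). For $\beta=2$ its correlation kernel is the extended Bessel kernel \cite{FNH99}
\begin{equation}
\bK_{J_\nu}(s,x;t,y)=\int_0^\infty du\,\big\{\1(u<1)-\1(s>t)\big\}\,
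e^{-2u(s-t)}J_\nu(2\sqrt{ux})J_\nu(2\sqrt{uy}).
\label{eqn:extB}
\end{equation}
The result applies to every infinite configuration satisfying (\ref{eqn:C}). From it we obtain the exact domain of attraction of each Bessel equilibrium and the list of all stationary measures with infinitely many particles (Theorem \ref{thm:Relax}). This answers the question in (i). Theorem \ref{thm:Univ} also applies to sequences of finite systems. There the closest result is the short-time universality of Che and Lopatto \cite{CL19} for singular values of real matrices. It comes with a rate, but requires regular initial data. We assume no regularity and obtain no rate.

The proofs combine two facts: (\ref{eqn:SDE}) preserves the coordinatewise order, and the Stieltjes transform on the negative axis is monotone for this order. Several of the tools have precedents. Burgers-type equations for Stieltjes transforms appear in \cite{RS93} and, for infinite systems, in \cite{HZ24,AL26}. Lemma \ref{lem:local} is a variant of the method of characteristics \cite{HL19,SW19}, in which we follow the subordination point of free convolution \cite{Bia97}. Coupling by common BMs was used for universality in \cite{BEYY16}. Huang and Zhang \cite{HZ24} characterized the Airy$_\beta$ line ensemble by a comparison started in the distant past, and Lemma \ref{lem:unique} follows the same plan.

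Section 2 fixes the notation and states the theorems. Section 3 collects the properties of Stieltjes transforms and of solutions that we need. The theorems are proved in Section 4.

\section{Preliminaries and Main Results}

For $\x\in\W$ let $N(\x)\le\infty$ be the number of finite coordinates. Sums and products run over finite coordinates only. The order $\x\le\y$ and the minimum $\x\wedge\y$ are coordinatewise. We use two operations:
\begin{description}
\item[(truncation)] $\x^{[N]}=(x_1,\dots,x_N,\infty,\infty,\dots)$,
\item[(dilatation)] $c\x=(cx_i)_{i\ge1}$ for $c>0$. The image of a measure $\lambda$ under this map is written $c\circ\lambda$.
\end{description}
For $u,r>0$ put
$$
S_p(u;\x)=\sum_i\frac1{(u+x_i)^p},\qquad S=S_1,\qquad m(r;\x)=rS(r^2;\x).
$$
Let $\mX$ be the set of $\x\in\W$ satisfying (\ref{eqn:C}), and let $\mX_\infty=\{\x\in\mX:N(\x)=\infty\}$. With the metric
$$
\dist(\x,\y)=\sum_{i=1}^\infty\Big|\frac1{1+x_i}-\frac1{1+y_i}\Big|\qquad(1/\infty=0),
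$$
$\mX$ is isometric to a closed subset of $\ell^1$. Convergence in $\mX$ implies vague convergence.

Consider a filtered probability space carrying independent BMs $B_i$. A {\it solution from} $\x\in\W$ is an adapted $\W$-valued process $\X$ with $\X(0)=\x$ whose first $N(\x)$ coordinates are finite and continuous, the others being $\infty$, and which has the following properties almost surely. The finite coordinates are distinct for a.e.\ $t$, they satisfy
\begin{equation}
\int_0^T\sum_{j:j\ne i}\frac{X_i(t)}{|X_i(t)-X_j(t)|}\,dt<\infty\quad\mbox{for all } T<\infty,
\label{eqn:int}
\end{equation}
and (\ref{eqn:SDE}) holds for them in integral form.

\begin{thm}
\label{thm:SDE}
{\rm (i)} A solution from $\x\in\W$ exists if and only if $\x\in\mX$. In this case it is strong and pathwise unique, and we denote it by $\X^{\x}$. Its paths are continuous in $\mX$, and $\X^{\x^{[N]}}\to\X^{\x}$ in $C([0,\infty),\mX)$ almost surely. \\
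{\rm (ii)} If $\y\le\x$ in $\mX$, then $\X^{\y}(t)\le\X^{\x}(t)$ for all $t$ almost surely. If $\x^k\to\x$ in $\mX$, then $\X^{\x^k}\to\X^{\x}$ in $C([0,\infty),\mX)$ in probability. The solutions form a strong Markov process on $\mX$. \\
{\rm (iii)} If $\beta\ge1$, then almost surely no two particles meet at any time $t>0$. \\
{\rm (iv)} If $\x\in\W\setminus\mX$, then for every $i$ and $t>0$, $X_i^{\x^{[N]}}(t)\to0$ almost surely as $N\to\infty$.
\end{thm}

We write $P_t$ for the transition semigroup. By (ii) it preserves bounded continuous functions on $\mX$. Since $c\X^{\x}(\cdot/c)$ is a solution from $c\x$ with rescaled BMs,
\begin{equation}
(c\circ\lambda)P_{ct}=c\circ(\lambda P_t).
\label{eqn:scale}
\end{equation}

The transition density of the squared Bessel process of index $\nu$ is
$$
p(t,y|z)=\frac{y^\nu e^{-(y+z)/2t}}{(2t)^{\nu+1}}f_\nu\Big(\frac{yz}{4t^2}\Big),\qquad
f_\nu(w)=\sum_{j=0}^\infty\frac{w^j}{j!\,\Gamma(j+\nu+1)}.
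$$
It is entire in $z$. With $\x\in\mX$ we associate the entire function
$$
\Pi(z)=\prod_i\Big(1-\frac{1+z}{1+x_i}\Big).
$$
Let ${\cal C}$ be the contour $\{-1+re^{\pm\pi\sqrt{-1}/4}:r\ge0\}$, oriented counterclockwise around $\R_+$. A process is called {\it determinantal} with kernel $\mbK$ if its multitime correlation function at points $(t_j,y_j)\in(0,\infty)^2$ is $\det[\mbK(t_j,y_j;t_k,y_k)]$.

\begin{thm}
\label{thm:Det}
Let $\beta=2$. For every $\x\in\mX$ the process $\sum_i\delta_{X_i^{\x}(t)}$ is determinantal with the kernel
\begin{eqnarray}
\mbK^{\x}(s,x;t,y)&=&\frac1{2\pi\sqrt{-1}}\int_{\cal C}dz\int_0^\infty dv\,
p(s,x|z)\,\frac{\Pi(z)-\Pi(-v)}{(z+v)\Pi(z)}\,p(t,v|-y)\nonumber\\
&&-\1(s>t)\,p(s-t,x|y).
\label{eqn:K}
\end{eqnarray}
The integral converges absolutely.
\end{thm}

Let $\x\in\mX$ and $t>0$ satisfy $\beta tS(0+;\x)>1$. Define $\eta=\eta(\x,t)>0$, the scale $a$, and the effective number of particles $n$ by
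\begin{equation}
\sum_i\frac{\beta t}{\eta^2+x_i}=1,\qquad
a(\x,t)=\frac{\eta}{\beta t}=m(\eta;\x),\qquad
n(\x,t)=\sum_i\Big(\frac{\eta^2}{\eta^2+x_i}\Big)^2 .
\label{eqn:eta}
\end{equation}

\begin{thm}
\label{thm:Univ}
For every $\beta>0$ and $\nu>-1$ there is a $(P_t)$-invariant probability measure $\mu$ on $\mX_\infty$ with the following properties. \\
{\rm (i)} Let $\x^k\in\mX$ and $t_k>0$ be any sequences with $n(\x^k,t_k)\to\infty$, and put $a_k=a(\x^k,t_k)$. Then
$$
\Big(a_k^2\,\X^{\x^k}(t_k+s/a_k^2)\Big)_{s\ge0}
$$
converges in law in $C([0,\infty),\mX)$ to the stationary solution with initial law $\mu$. \\
{\rm (ii)} $\mu$-almost surely, $x_1>0$ and $x_i\sim(\pi i/2)^2$ as $i\to\infty$. \\
{\rm (iii)} $\mu$ is the limit law of $(N\lambda_1,\dots,N\lambda_N,\infty,\dots)$, where $0<\lambda_1<\dots<\lambda_N$ has density proportional to $\prod_{i<j}(\lambda_j-\lambda_i)^\beta\prod_i\lambda_i^{\kappa/2-1}e^{-\beta\lambda_i/2}$. For $\beta=2$ the stationary solution is determinantal with the kernel (\ref{eqn:extB}).
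\end{thm}

By (iii), $\mu$ is the hard-edge point process of Ram\'{\i}rez and Rider \cite{RR09}.

\begin{thm}
\label{thm:Relax}
{\rm (i)} For every $\x\in\mX_\infty$, with $a=a(\x,t)$, the process $(a^2\X^{\x}(t+s/a^2))_{s\ge0}$ converges in law as $t\to\infty$ to the stationary solution with initial law $\mu$. \\
{\rm (ii)} For $\x\in\mX_\infty$, the configuration $\sum_i\delta_{X_i^{\x}(t)}$ converges in law in $\mM^+$ as $t\to\infty$ if and only if
$$
\varrho=\lim_{L\to\infty}\frac{\sharp\{i:x_i\le L\}}{\sqrt L}
$$
exists and is finite. If $\varrho=0$, the limit is the empty configuration. If $\varrho>0$, then $\X^{\x}(t+\cdot)$ converges in law in $C([0,\infty),\mX)$ to the stationary solution with initial law $(\pi\varrho/2)^{-2}\circ\mu$. \\
{\rm (iii)} The $(P_t)$-invariant probability measures on $\mX_\infty$ are exactly the mixtures of the measures $c\circ\mu$, $c\in(0,\infty)$. The mixing measure is unique.
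\end{thm}

\noindent{\bf Remark 1.}
For $x_i=i^\gamma$ with $\gamma>1$, (\ref{eqn:eta}) gives $a(\x,t)^2\sim{\rm const}\cdot t^{(2-\gamma)/(\gamma-1)}$. The configuration $x_i=i\log^2(i+1)$ lies outside the classes of \cite{KT11a,KT11b}. For it $S(u;\x)\sim1/\log u$, so that $\log a(\x,t)^2\sim\beta t$. Each particle then approaches the origin exponentially fast, while the dilated configuration converges to $\mu$.
\vskip 0.3cm

\noindent{\bf Remark 2.}
The squared zeros of $J_\nu$ have $\varrho=1/\pi$, so the limit from them is $4\circ\mu$. Theorem 2.3 (ii) of \cite{KT11a} should be read with this dilatation: the completeness relation in its proof produces $\delta(4w-u)$.

\section{Some Properties of Stieltjes Transforms and Solutions}

Unless stated otherwise, $C$ denotes a constant depending only on $\beta$ and $\nu$, which may change from line to line.

\subsection{Stieltjes transforms on the negative axis}

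The function $S(u;\cdot)$ is Lipschitz on $\mX$, with constant $1$ if $u\ge1$. For $\y\le\x$ and $u\ge1$, put $w=S(u;\y)-S(u;\x)$. Termwise comparison gives
\begin{equation}
u^{-2}\dist(\x,\y)\le w\le\dist(\x,\y),\qquad
0\le S_p(u;\y)-S_p(u;\x)\le pu^{1-p}w .
\label{eqn:Sp}
\end{equation}
Since $m(r;\x)/r$ decreases and $rm(r;\x)$ does not decrease in $r$, for $N(\x)\ge1$ we have
\begin{equation}
c\wedge c^{-1}\le m(cr;\x)/m(r;\x)\le c\vee c^{-1}.
\label{eqn:harnack}
\end{equation}

\begin{lem}
\label{lem:tight}
A sequence of probability measures $\lambda_k$ on $\mX$ is tight if
$$
\lim_{u\to\infty}\limsup_{k\to\infty}\lambda_k\big(S(u;\cdot)>\eps\big)=0\quad\mbox{for every }\eps>0.
$$
\end{lem}
\pf
Since $S(u;\x)\downarrow0$ as $u\to\infty$, we may replace $\limsup_k$ by $\sup_k$. Hence there are sets, of probability arbitrarily close to one under all $\lambda_k$, on which $S(u;\cdot)\to0$ uniformly. On such a set $S(1;\x)\le\inf_{u\ge1}uS(u;\x)$ is bounded by some $A$, so $1+x_i\ge i/A$. For $i>A(1+u)$ we then have $(1+x_i)^{-1}\le2(u+x_i)^{-1}$. Thus the tails of the series (\ref{eqn:C}) are uniformly small, and the set is relatively compact. \qed

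The next lemma is a form of the Hardy--Littlewood Tauberian theorem.

\begin{lem}
\label{lem:tauber}
Let $a\in[0,\infty)$, $\x^k\in\mX$ and $R_k>0$. If $m(\rho R_k;\x^k)\to a$ for every $\rho>0$, then $R_k^{-1}\sharp\{i:x_i^k\le R_k^2\}\to2a/\pi$. For fixed $\x\in\mX$, $m(r;\x)\to a$ as $r\to\infty$ if and only if $L^{-1/2}\sharp\{i:x_i\le L\}\to2a/\pi$ as $L\to\infty$.
\end{lem}
\pf
Let $\sigma_k$ give mass $1/R_k$ to each point $(x_i^k)^{1/2}/R_k$. Then $\int\rho(\rho^2+y^2)^{-1}\sigma_k(dy)=m(\rho R_k;\x^k)$, so the measures $(1+y^2)^{-1}\sigma_k(dy)$ on $[0,\infty]$ have bounded mass. Write a limit point as $b\delta_\infty+(1+y^2)^{-1}\sigma(dy)$. It satisfies $b\rho+\int\rho(\rho^2+y^2)^{-1}\sigma(dy)=a$ for all $\rho>0$. Hence $b=0$, and $\sigma(dy)=(2a/\pi)dy$ by uniqueness of the Stieltjes transform. This proves the first assertion and one half of the second. The other half follows by dominated convergence from
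$m(r;\x)=\int_0^\infty r^{-1}\sharp\{i:x_i\le r^2v\}(1+v)^{-2}dv$. \qed

For $\x\in\mX$ with $N(\x)\ge1$, $\rho>0$ and $t\ge0$, the equation $\rho/r+\beta tS(r^2;\x)=1$ has a unique root $r\ge\rho$, which is continuous in $\x$. We put $V(\rho,t;\x)=m(r;\x)$. Thus
\begin{equation}
V=m(r;\x),\qquad r=\rho+\beta tV.
\label{eqn:V}
\end{equation}

\begin{lem}
\label{lem:V}
If $a(\x^k,t_k)=1$ and $n(\x^k,t_k)\to\infty$, then $t_k\to\infty$, and $V(\rho,t_k-T;\x^k)\to1$ for all $\rho>0$ and $T\ge0$.
\end{lem}
\pf
We drop $k$ and $\x^k$ from the notation. We have $\eta=\beta t$, $m(\eta)=1$ and $n\le\eta m(\eta)=\beta t$, so $t\to\infty$. The root $r$ in question is the point where $h(r)=r-\beta(t-T)m(r)-\rho$ changes sign from negative to positive. For fixed $c>0$,
$$
h(c\eta)=c(c^2-1)\sum_i\frac{\eta^4}{(c^2\eta^2+x_i)(\eta^2+x_i)}+\beta Tm(c\eta)-\rho .
$$
The sum is at least $n/(c^2\vee1)$, and $m(c\eta)$ is bounded by (\ref{eqn:harnack}). So $h(c\eta)$ tends to $+\infty$ for $c>1$ and to $-\infty$ for $c<1$. Therefore $r/\eta\to1$, and $m(r)\to1$ by (\ref{eqn:harnack}). \qed

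\subsection{Comparison and conservative form}

We use the following fact \cite[Lemma IX.3.3]{RY99}. If a continuous semimartingale $Z$ satisfies $\int_0^t\1(Z>0)Z^{-1}d\langle Z\rangle<\infty$ for all $t$, then its local time at $0$ vanishes. By Tanaka's formula this means
\begin{equation}
dZ^+=\1(Z>0)\,dZ .
\label{eqn:LT}
\end{equation}
The proof of the next lemma is the usual uniqueness argument for finite systems \cite{GM14,LMS26}.

\begin{lem}
\label{lem:comp}
Let $\X$ and $\Y$ be solutions from $\x$ and $\y$ with the same BMs. If $N=N(\x)<\infty$ and $\y\le\x$, then $\Y(t)\le\X(t)$ for all $t$ almost surely.
\end{lem}
\pf
Put $U_i=Y_i-X_i$ for $i\le N$. Since $d\langle U_i\rangle\le4|U_i|dt$, (\ref{eqn:LT}) applies to $U_i$. The particles $Y_j$ with $j>N$ contribute nonpositive terms to the drift of $\sum_{i\le N}U_i^+$. A pair $i<j\le N$ contributes
$$
2\beta\big\{\1(U_j>0)-\1(U_i>0)\big\}\Big(\frac{Y_i}{Y_j-Y_i}-\frac{X_i}{X_j-X_i}\Big).
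$$
This is nonpositive, because on $\{0\le x<y\}$ the function $x/(y-x)$ is nondecreasing in $x$ and nonincreasing in $y$. So $\sum_{i\le N}U_i^+$ is a nonnegative local supermartingale starting from $0$, and it vanishes. \qed

Put $\kappa_k=\kappa+2\beta(k-1)$ and
$$
Q_k(\x)=2\beta\sum_{i\le k<j}\frac{x_i}{x_j-x_i},\qquad Q_0=0 .
$$
The function $Q_k$ is continuous on $\{\x\in\mX:x_k<x_{k+1}\}$, and the drift of $X_k$ in (\ref{eqn:SDE}) equals $\kappa_k+Q_{k-1}(\X)-Q_k(\X)$. The following lemma, in the spirit of C\'epa and L\'epingle \cite{CL97}, shows that no boundary terms appear in limits of solutions.

\begin{lem}
\label{lem:closure}
Let $\X$ be an adapted $\W$-valued process with $N$ finite continuous coordinates, $1\le N\le\infty$. Suppose that they satisfy
\begin{equation}
dX_k=2\sqrt{X_k}\,dB_k+\kappa_k\,dt+dA_{k-1}-dA_k ,
\label{eqn:cons}
\end{equation}
where the $A_k$ are continuous, adapted and nondecreasing, and $A_N=0$ if $N<\infty$. Suppose also that $dA_0=0$ on $\{t:X_1>0\}$, and that $dA_k=Q_k(\X)dt$ on $\{t:X_k<X_{k+1}\}$ for $k\ge1$. Then $\X$ is a solution, and $X_1(t)>0$ for a.e.\ $t$.
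\end{lem}
\pf
Applying (\ref{eqn:LT}) to $X_k\ge0$ gives $\1(X_k=0)dX_k=0$. Hence
\begin{equation}
dA_k=dA_{k-1}+\kappa_k\,dt\quad\mbox{on }\{X_k=0\}.
\label{eqn:zero}
\end{equation}
For $1\le k<N$, the gap $Z=X_{k+1}-X_k$ has $d\langle Z\rangle=4(Z+2X_k)dt$, and $2\beta\1(Z>0)X_kZ^{-1}dt\le dA_k$. So (\ref{eqn:LT}) gives $\1(Z=0)dZ=0$. The martingale part and the finite variation part vanish separately, that is,
\begin{equation}
X_k\,dt=0,\qquad dA_{k-1}-2dA_k+dA_{k+1}=2\beta\,dt\quad\mbox{on }\{X_k=X_{k+1}\}.
\label{eqn:gap}
\end{equation}

On $\{X_q=0<X_{q+1}\}$ we have $dA_q=Q_q(\X)dt=0$. By (\ref{eqn:zero}), the measures $dt,dA_0,\dots,dA_q$ all vanish on this set. Next let $E=\{X_{p-1}<X_p=\dots=X_q<X_{q+1}\}$, where $1\le p<q$ and $X_0=0$. By (\ref{eqn:gap}), $E$ is Lebesgue null, and so $dA_{p-1}=dA_q=0$ on $E$. By (\ref{eqn:gap}) again, the mass which $dA_k$ gives to $E\cap[0,T]$ is an affine function of $k\in\{p-1,\dots,q\}$. It is therefore zero.

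Since $\X(t)\in\W$, every cluster of equal coordinates is finite. We conclude that $\{X_k=X_{k+1}\}$ is null for both $dt$ and $dA_k$, for all $0\le k<N$. Thus $dA_k=Q_k(\X)dt$ everywhere, which gives (\ref{eqn:int}) and (\ref{eqn:SDE}). \qed

Finite systems are known to be well posed; see \cite{GM14} for $\beta\ge1$ and \cite{Mal26,LMS26} for all $\beta>0$. For completeness we derive this from Lemma \ref{lem:closure}.

\begin{lem}
\label{lem:finite}
If $N=N(\x)<\infty$, there is a pathwise unique strong solution from $\x$.
\end{lem}
\pf
By Lemma \ref{lem:comp} and the Yamada--Watanabe theorem, it suffices to find a weak solution. On the cone $D=\{0\le x_1\le\dots\le x_N\}\subset\R^N$, replace $2\sqrt{x_k}$ by $2\sqrt{x_k+\eps}$, and $Q_k$ by
$Q_k^\eps=2\beta\sum_{i\le k<j}(x_i\wedge\eps^{-1})/(x_j-x_i+\eps)$.
An SDE with Lipschitz coefficients and normal reflection in a convex domain has a solution \cite{Tan79}. We obtain $\X^\eps$ satisfying (\ref{eqn:cons}) with the modified diffusion coefficient and $dA_k^\eps=Q^\eps_kdt+dl_k$. Here $l_k$ increases only on the face $\{x_k=x_{k+1}\}$, with $x_0=0$. For any $\y\in D$, summation by parts gives
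$$
\sum_{k=1}^N(X^\eps_k-y_k)(dA^\eps_{k-1}-dA^\eps_k)\le\sum_{k=1}^{N-1}(X^\eps_{k+1}-X^\eps_k)Q_k^\eps\,dt\le C|\X^\eps|\,dt .
$$
In this proof $C$ may depend on $\x$ and on a time horizon $T$, but not on $\eps\le1$. With $\y=0$, It\^o's formula and Gronwall's lemma bound all moments of $\sup_{t\le T}|\X^\eps(t)|$. With $\y=\X^\eps(s)$, It\^o's formula for $|\X^\eps-\y|^2$ shows that $F=\sup_{s\le t\le s+h}\E|\X^\eps(t)-\X^\eps(s)|^4$ satisfies $F\le Ch^2+Ch\sqrt F$. Hence $F\le Ch^2$, and the laws of the $\X^\eps$ are tight.

Along a subsequence, $\X^\eps$, the BMs and the stochastic integrals converge jointly in law \cite[Theorem 2.2]{KP91}. So do the $A_k^\eps$, as one sees by summing the equations with indices greater than $k$. Take a representation in which the convergence is almost sure and locally uniform. On a compact time interval on which the limit has $X_k<X_{k+1}$, $l_k$ is eventually constant and $Q_k^\eps(\X^\eps)\to Q_k(\X)$ uniformly. So Lemma \ref{lem:closure} applies to the limit. \qed

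\subsection{Evolution of the Stieltjes transform}

The generator of the finite system maps $S(u;\cdot)$ to
\begin{equation}
G(u;\cdot)=\beta S_1^2-2\beta uS_1S_2+(4-\kappa-\beta)S_2+(2\beta-4)uS_3 .
\label{eqn:G}
\end{equation}
Indeed, with $f_i=(u+x_i)^{-1}$, the one-particle terms are $(4-\kappa)f_i^2-4uf_i^3$, and each ordered pair $i\ne j$ gives $\beta f_if_j(1-uf_i-uf_j)$. Since $uS_{p+1}\le S_p$, we have $|G|\le C(S+S^2)$ for $u\ge1$.

For an infinite system the corresponding It\^o formula could contain an extra term, a flux coming from infinity. The key to uniqueness is that this term vanishes for every solution.

\begin{lem}
\label{lem:Ito}
Let $\Y$ be any solution from $\y\in\W$. Then $\y\in\mX$, and $\Y$ has continuous paths in $\mX$. For $u\ge1$,
\begin{equation}
S(u;\Y(t))=S(u;\y)+M_t(u)+\int_0^tG(u;\Y(s))\,ds,
\label{eqn:Ito}
\end{equation}
where $M(u)$ is a continuous local martingale.
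\end{lem}
\pf
We may assume $N(\y)=\infty$. Write $S_t(u)=S(u;\Y(t))$ and $S^k_t(u)=S(u;\Y(t)^{[k]})$ in this proof. By It\^o's formula,
\begin{equation}
S_t^k(u)=S^k_0(u)+M^k_t(u)+\int_0^tG(u;\Y(s)^{[k]})\,ds+F^k_t(u),
\label{eqn:Itok}
\end{equation}
where
$$
M_t^k(u)=-\sum_{i\le k}\int_0^t\frac{2\sqrt{Y_i}\,dB_i}{(u+Y_i)^2},\qquad
F^k_t(u)=2\beta\int_0^t\sum_{i\le k<j}\frac{Y_i\,ds}{(Y_j-Y_i)(u+Y_i)^2}.
$$
Note that $F^k(u)$ is nondecreasing, and that $d\langle M^k(u)\rangle\le4S^k(u)dt$.

\vskip 0.2cm
\noindent{\it Step 1: an a priori bound.}
Take $u=1$. By Dini's theorem, $Y_i\to\infty$ uniformly on $[0,T+1]$. Choose a random $i$ with $Y_i\ge1$ on this interval. Then $(1+Y_j)^{-1}\le Y_i/(Y_j-Y_i)$ for $j>i$, and (\ref{eqn:int}) gives $\int_0^{T+1}S_s\,ds<\infty$. In particular $S_{T'}<\infty$ for some random $T'\in[T,T+1]$.

The martingale $\widetilde M^k=\int(1+S^k)^{-1}dM^k$ has $d\langle\widetilde M^k\rangle\le dt$. By (\ref{eqn:Itok}) and the bound on $G$, the process
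$\log(1+S^k_t)-\widetilde M^k_t+C\int_0^t(1+S_s)ds$
is nondecreasing. Hence
$$
\sup_{t\le T}\log(1+S_t^k)\le\log(1+S_{T'})+C\int_0^{T+1}(1+S_s)\,ds+2\sup_{t\le T+1}|\widetilde M_t^k| .
$$
By Doob's inequality and Fatou's lemma, the last term has an almost surely finite $\liminf$ as $k\to\infty$. The left side increases with $k$. So $\sup_{t\le T}S_t(1)<\infty$, and in particular $\y\in\mX$.

\vskip 0.2cm
\noindent{\it Step 2: the flux vanishes.}
By Step 1 and dominated convergence, $M^k(u)$ converges locally uniformly in probability to a local martingale $M(u)$ with $d\langle M(u)\rangle\le4S(u)dt$. The integral of $G$ in (\ref{eqn:Itok}) also converges locally uniformly. So for fixed $t$, $F^k_t(u)$ converges in probability to
$$
F_t(u)=S_t(u)-S_0(u)-M_t(u)-\int_0^tG(u;\Y(s))\,ds\ge0 .
$$
As $u\to\infty$, $S_s(u)\to0$ boundedly on $[0,t]$. Hence $F_t(u)\to0$ in probability.

Now fix $v>u$ and $\eps>0$. There is a random $I$ such that $(v+Y_i)^2\le(1+\eps)(u+Y_i)^2$ on $[0,t]$ for all $i>I$. By (\ref{eqn:int}), the terms of $F_t^k(u)$ with $i\le I$ tend to $0$ as $k\to\infty$. Therefore $F_t(u)\le(1+\eps)F_t(v)$. Letting $v\to\infty$ gives $F_t(u)=0$.

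Since $F^k(u)$ is monotone in time, it tends to $0$ locally uniformly in probability. Thus $S^k(u)\uparrow S(u)$ locally uniformly. This gives (\ref{eqn:Ito}), and for $u=1$ the continuity of $\Y$ in $\mX$. \qed

\begin{lem}
\label{lem:stab}
Let $\X$ and $\Y$ be solutions from $\x$ and $\y$ with the same BMs, such that $\Y(t)\le\X(t)$ for all $t$. Then for $u\ge1$ and $T,\eps>0$,
\begin{equation}
\P\Big(\sup_{t\le T}\dist(\X(t),\Y(t))\ge\eps\Big)\le e^{CT}\Big\{S(u;\y)+\frac{u^2}{\eps}\dist(\x,\y)\Big\}.
\label{eqn:stab}
\end{equation}
\end{lem}
\pf
Let $\sigma=\inf\{t:S(u;\Y(t))\ge1\}$. Before $\sigma$ we have $G(u;\Y)\le CS(u;\Y)$. So $e^{-Ct}S(u;\Y(t))$, stopped at $\sigma$, is a supermartingale, and $\P(\sigma\le T)\le e^{CT}S(u;\y)$.

Put $w_t=S(u;\Y(t))-S(u;\X(t))\ge0$. The product $S_1S_2$ is at least as large at $\Y$ as at $\X$, and it enters (\ref{eqn:G}) with a negative sign. The other terms are controlled by (\ref{eqn:Sp}). Hence $G(u;\Y)-G(u;\X)\le Cw$ before $\sigma$, and $e^{-Ct}w_t$, stopped at $\sigma$, is a nonnegative supermartingale. The maximal inequality and (\ref{eqn:Sp}) give (\ref{eqn:stab}). \qed

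\section{Proofs of Theorems}

\subsection{Proof of Theorem \ref{thm:SDE}}

Part (iv) is not needed elsewhere, and is proved at the end of Section 4.3.

\vskip 0.2cm
\noindent(i) The necessity of $\x\in\mX$ is contained in Lemma \ref{lem:Ito}. Let $\x\in\mX_\infty$, and let $\X^N$ be the solution from $\x^{[N]}$. By Lemma \ref{lem:comp}, $\X^N$ decreases to a process $\X$, which is adapted to the BMs. Apply (\ref{eqn:stab}) to $\X^N$ and $\X^{N'}$, and let first $N,N'\to\infty$ and then $u\to\infty$. This shows that $(\X^N)$ is Cauchy in probability in $C([0,T],\mX)$. By monotonicity it converges to $\X$ in this space almost surely.

Since $X_i\le X_i^i<\infty$, each coordinate converges locally uniformly. Hence
$$
\int_0^tQ_k(\X^N)\,ds=\sum_{i\le k}\Big\{x_i+\int_0^t2\sqrt{X^N_i}\,dB_i+\kappa_it-X_i^N(t)\Big\}
$$
converges locally uniformly in probability to a continuous nondecreasing process $A_k$, and (\ref{eqn:cons}) holds with $A_0=0$. By the continuity of $Q_k$, $dA_k=Q_k(\X)dt$ on $\{X_k<X_{k+1}\}$. Lemma \ref{lem:closure} shows that $\X$ is a strong solution.

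Let $\Y$ be any solution from $\x$, and construct $\X^N$ from its BMs. Then $\Y\le\X^N$ by Lemma \ref{lem:comp}, and (\ref{eqn:stab}) gives $\X^N\to\Y$ in probability. Thus $\Y=\X$.

\vskip 0.2cm
\noindent(ii) The order passes to the limit from the truncations. If $\x^k\to\x$, then $\z^k=\x^k\wedge\x\to\x$. Applying (\ref{eqn:stab}) to the solutions from $\x^k$ and $\z^k$, and to those from $\x$ and $\z^k$, we obtain the continuity in the initial point. Conditionally on the past at a finite stopping time, the shifted process is a solution from the current state. The strong Markov property therefore follows from uniqueness.

\vskip 0.2cm
\noindent(iii) We localize McKean's argument, as used in \cite{RS93}. By Fubini's theorem there is a countable dense set of times $s$ at which all particles are almost surely distinct. Fix such an $s$ and a finite $k$ with $2\le k\le N(\x)$. Let $\zeta$ be the first time after $s$ at which two of $X_1,\dots,X_{k+1}$ coincide. On $[s,\zeta)$ the drift of $H=\sum_{i<j\le k}\log(X_j-X_i)$ is
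$$
2(\beta-1)\sum_{i,j\le k,\ i\ne j}\frac{X_i}{(X_i-X_j)^2}
-2\beta\sum_{i<j\le k<l}\frac{X_l}{(X_l-X_i)(X_l-X_j)} .
$$
The terms with three distinct indices at most $k$ cancel, being second divided differences of a linear function. On the event $\{\zeta<\infty,\ X_k(\zeta)<X_{k+1}(\zeta)\}$ the drift is bounded below, while $H\to-\infty$ as $t\uparrow\zeta$. The local martingale part of $H$ would then tend to $-\infty$, which a time-changed BM cannot do. So this event is null.

Suppose now that $X_i(t)=X_{i+1}(t)<\infty$ for some $t>0$. Since $\X(t)\in\W$, there is $k>i$ with $X_k(t)<X_{k+1}(t)$. This inequality holds on $[s,t]$ for one of our times $s<t$. We are then in one of countably many null events. \qed

\subsection{Proof of Theorem \ref{thm:Det}}

Let $\x$ be finite with distinct positive points. The conditioned process solves (\ref{eqn:SDE}) \cite{KO01,KT11a}, so it has the law of $\X^{\x}$. By \cite[Theorem 2.1 (ii)]{KT11a} it is determinantal with the kernel
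$$
\sum_ip(s,x|x_i)\int_0^\infty dv\,p(t,v|-y)\prod_{j\ne i}\frac{x_j+v}{x_j-x_i}-\1(s>t)\,p(s-t,x|y).
$$
(The function written $p^{(\nu)}(-t,-v|y)$ there is our $p(t,v|-y)$.) By the residue theorem this equals (\ref{eqn:K}).

Any $\x\in\mX$ is the limit in $\mX$ of a sequence $\x^k$ of such configurations. The associated functions $\Pi_k$ converge to $\Pi$ locally uniformly. Put
$$
\Lambda_k(R)=\sum_i\log\Big(1+\frac R{1+x^k_i}\Big)=\int_1^{1+R}S(u;\x^k)\,du .
$$
Since $\sup_kS(u;\x^k)\to0$ as $u\to\infty$, we have $\sup_k\Lambda_k(R)=o(R)$. If $\arg w=\pm\pi/4$, then $|1-w|\ge(1-|w|)\vee2^{-1/2}\ge(1+|w|)^{-2}$. Therefore
$$
|\Pi_k(z)|\le e^{\Lambda_k(|1+z|)}\quad(z\in\C),\qquad
|\Pi_k(z)|\ge e^{-2\Lambda_k(|1+z|)}\quad(z\in{\cal C}).
$$
Using Cauchy's estimate for $\Pi_k'$, we find for every $\eps>0$ a constant $C_\eps$, independent of $k$, such that
$$
\Big|\frac{\Pi_k(z)-\Pi_k(-v)}{(z+v)\Pi_k(z)}\Big|\le C_\eps e^{\eps(|z|+v)},\qquad z\in{\cal C},\ v\ge0 .
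$$
The function $f_\nu$ has order $1/2$. So $x^{-\nu}p(s,x|z)$ and $v^{-\nu}p(t,v|-y)$ decay exponentially in $z\in{\cal C}$ and in $v$, uniformly for bounded $x$ and $y$. By dominated convergence, for fixed $s,t>0$, $x^{-\nu}\mbK^{\x^k}\to x^{-\nu}\mbK^{\x}$ locally boundedly on $\R_+^2$.

Let $t_1,\dots,t_M>0$, and let $g_1,\dots,g_M$ be continuous with compact support in $\R_+$. The expectation $\E\exp\{\sum_{l,i}g_l(X_i^{\x^k}(t_l))\}$ is the Fredholm series of $\mbK^{\x^k}$ with the test functions $e^{g_l}-1$. Since $x^\nu dx$ is locally finite, Hadamard's inequality shows that this series converges to that of $\mbK^{\x}$. The same bound with $2g_l$ in place of $g_l$ gives uniform integrability. By Theorem \ref{thm:SDE} (ii), the expectations converge to the one for $\X^{\x}$. This identifies the generating function of its multitime correlation functions. \qed

\subsection{Proof of Theorem \ref{thm:Univ}}

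We need two estimates which are uniform in the initial configuration. The first is a local law.

\begin{lem}
\label{lem:local}
Let $\x\in\mX$ with $N(\x)\ge1$, let $\rho,t>0$, and put $V_0=V(\rho,t;\x)$. For $0<\eps\le1/2$,
$$
\P\Big(|m(\rho;\X^{\x}(t))-V_0|>\eps V_0\Big)\le\frac{C}{(\eps\rho V_0)^2}.
$$
\end{lem}
\pf
By truncation we may assume that $N(\x)<\infty$. We may also assume $\rho V_0\ge1$. For $0\le s\le t$ put
$$
\tau=\beta(t-s),\qquad V_s=V(\rho,t-s;\X(s)),\qquad r=\rho+\tau V_s .
$$
By (\ref{eqn:V}), $V_s=\sum_i\varphi(r,X_i(s))$ with $\varphi(r,x)=r/(r^2+x)$. In particular $V_t=m(\rho;\X(t))$. Let $m'$ and $m''$ be the $r$-derivatives of $m(r;\X(s))$, and put $q=r^2S_2(r^2;\X(s))$. Then $q\le V/r$ and $m'=V/r-2q$, so that
$$
D:=1-\tau m'=\frac\rho r+2\tau q .
$$
It follows that
\begin{equation}
\frac1D\le\frac r\rho,\qquad\frac{\tau q}D\le\frac12,\qquad\frac qD\le\frac Vr ,
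\label{eqn:D}
\end{equation}
the last because $DV/r\ge q(\rho+2\tau V)/r\ge q$.

Since $D>0$, the implicit function theorem shows that $V_s$ is a smooth function of $(s,\X(s))$, hence a semimartingale. By (\ref{eqn:G}), $rG(r^2;\X)=\beta Vm'+e$ with $|e|\le Cq/r$. We apply It\^o's formula to $V=\sum_i\varphi(r,X_i)$, with $dr=\tau\,dV-\beta V\,ds$. The terms $\beta Vm'\,ds$ cancel, and
\begin{equation}
D\,dV=\sum_i2\sqrt{X_i}\,\varphi_x\,dB_i+e\,ds+\frac{\tau^2}2m''\,d\langle V\rangle+\tau\sum_i\varphi_{rx}\,d\langle V,X_i\rangle ,
\label{eqn:dV}
\end{equation}
where the derivatives of $\varphi$ are taken at $(r,X_i)$. Direct differentiation gives
$$
\sum_i4X_i\varphi_x^2\le\frac{4q}{r^2},\qquad|\varphi_{rx}|\le\frac{3|\varphi_x|}r,\qquad|m''|\le\frac{6q}r .
$$
From (\ref{eqn:dV}) we read off $d\langle V,X_i\rangle=4D^{-1}X_i\varphi_x\,ds$. If $b$ denotes the drift of $V$, then by (\ref{eqn:D})
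$$
\frac{d\langle V\rangle}{ds}\le\frac{4q}{r^2D^2}\le\frac{4V}{\rho r^2},\qquad
|b|\le C\Big(\frac q{rD}+\frac{\tau^2q^2}{r^3D^3}+\frac{\tau q}{r^3D^2}\Big)\le\frac C{r^2}\Big(V+\frac1\rho\Big).
$$
Let $\sigma=t\wedge\inf\{s:|V_s-V_0|\ge\eps V_0\}$. Before $\sigma$ we have $V_0/2\le V\le2V_0$, and so
$$
\int_0^\sigma\frac{ds}{r^2}\le\frac1\beta\int_0^\infty\frac{d\tau}{(\rho+\tau V_0/2)^2}=\frac2{\beta\rho V_0}.
$$
Hence $\langle V\rangle_\sigma\le C/\rho^2$ and $\int_0^\sigma|b|ds\le C/\rho$. Thus $\E(V_\sigma-V_0)^2\le C/\rho^2$, and Chebyshev's inequality gives the claim. \qed

The second estimate says that a summable change of the initial positions is forgotten.

\begin{lem}
\label{lem:forget}
Let $\theta=(\kappa/4)\wedge(1/2)$. For $\y\le\x$ in $\mX_\infty$,
$$
\E\,\dist(\X^{\x}(t),\X^{\y}(t))\le(1+\kappa t/2)^{-\theta}\sum_i(x_i-y_i).
$$
\end{lem}
\pf
By Fatou's lemma it suffices to treat the solutions $\Y\le\X$ from $\y^{[N]}$ and $\x^{[N]}$. For $0\le s\le t$ put $u=1+\kappa(t-s)/2$ and $h_s(z)=(u+z)^{1-\theta}/(1-\theta)$. The drift of $\sum_ih_s(X_i(s))$ is
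$$
\sum_i\Big\{\frac{\kappa/2-2\theta}{(u+X_i)^\theta}+\frac{2\theta u}{(u+X_i)^{1+\theta}}\Big\}
+\beta\sum_{i\ne j}\frac{g(X_i)-g(X_j)}{X_i-X_j},
$$
where $g(z)=zh_s'(z)=(u+z)^{1-\theta}-u(u+z)^{-\theta}$. Since $\kappa/2\ge2\theta$ and $g$ is concave, this expression is nonincreasing in every coordinate. Therefore $\sum_i\{h_s(X_i(s))-h_s(Y_i(s))\}$ is a nonnegative local supermartingale. At $s=0$ it is at most $(1+\kappa t/2)^{-\theta}\sum_i(x_i-y_i)$. At $s=t$ it is at least $\dist(\X(t),\Y(t))$, because $(1+z)^{-\theta}\ge(1+z)^{-2}$. \qed

Let $C_1$ be four times the constant in Lemma \ref{lem:local}. Let $\cK$ be the set of probability measures $\lambda$ on $\mX$ such that
\begin{equation}
\lambda\big(|m(\rho;\cdot)-1|>\eps\big)\le\frac{C_1}{(\eps\rho)^2}\quad\mbox{for all }\rho>0,\ 0<\eps\le1/2 .
\label{eqn:classK}
\end{equation}
Put $\cL=\bigcap_{T\ge0}\{\lambda P_T:\lambda\in\cK\}$.

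\begin{lem}
\label{lem:unique}
{\rm (i)} For every $c>1$ and $\eps>0$ there is $I$ such that, for all $\lambda\in\cK$,
$$
\lambda\Big(c^{-1/2}\le\frac{x_i}{(\pi i/2)^2}\le c^{1/2}\ \mbox{ for all }i\ge I\Big)\ge1-\eps .
$$
{\rm (ii)} $\cL$ has at most one element.
\end{lem}
\pf
(i) For $J\ge16$, let $E_J$ be the set of $\x$ such that $|m(j;\x)-1|\le j^{-1/4}$ for all integers $j\ge J$. By (\ref{eqn:classK}), $\lambda(E_J)\ge1-CJ^{-1/2}$. By (\ref{eqn:harnack}), $m(r;\x)\to1$ as $r\to\infty$ uniformly on $E_J$. Apply Lemma \ref{lem:tauber} to arbitrary sequences $\x^k\in E_J$ and $R_k\to\infty$. It shows that $R^{-1}\sharp\{i:x_i\le R^2\}\to2/\pi$ uniformly on $E_J$, which implies (i).

(ii) Let $\lambda,\lambda'\in\cL$. Fix $c>1$ and $\eps>0$, and take $I$ from (i). For each $T$, by (\ref{eqn:scale}), there are $\lambda_T,\lambda'_T\in\cK$ with
$$
\lambda=\lambda_TP_T,\qquad c\circ\lambda'=(c\circ\lambda'_T)P_T .
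$$
Sample $\x$ from $\lambda_T$ and $\y$ from $c\circ\lambda_T'$, independently of the BMs, and put $\z=\x\wedge\y$. With probability at least $1-2\eps$ we have $x_i\le c^{1/2}(\pi i/2)^2\le y_i$ for all $i\ge I$. In that case
$$
\sum_i(x_i-z_i)\le K:=c^{1/2}I(\pi I/2)^2,
$$
and $K$ does not depend on $T$. Let $\Phi:\mX\to[0,1]$ be nondecreasing and Lipschitz with constant $L$. Since $\X^{\z}\le\X^{\y}$, Lemma \ref{lem:forget} applied to $\z\le\x$ gives
$$
\int\Phi\,d\lambda\le\int\Phi\,d(c\circ\lambda')+2\eps+LK(1+\kappa T/2)^{-\theta}.
$$
Let $T\to\infty$, then $\eps\downarrow0$, then $c\downarrow1$. We get $\int\Phi\,d\lambda\le\int\Phi\,d\lambda'$, and by symmetry equality holds. The monomials in the variables $1-(1+x_i)^{-1}$ are functions of this kind, and they determine the measure. So $\lambda=\lambda'$. \qed

\noindent{\it Proof of Theorem \ref{thm:Univ}.} \,
(i) The map $(\x,t)\mapsto(c\x,ct)$ leaves $n$ unchanged and divides $a^2$ by $c$. By scaling we may therefore assume $a_k=1$. For $T\ge0$ and large $k$, let $\lambda_T^k$ be the law of $\X^{\x^k}(t_k-T)$. Lemmas \ref{lem:V} and \ref{lem:local} give
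$$
\limsup_{k\to\infty}\lambda^k_T\big(|m(\rho;\cdot)-1|>\eps\big)\le\frac{C_1}{(\eps\rho)^2},\qquad\rho>0,\ 0<\eps\le1/2 .
$$
Since $S(\rho^2;\cdot)=m(\rho;\cdot)/\rho$, the sequence $(\lambda_T^k)_k$ is tight by Lemma \ref{lem:tight}. Its limit points lie in $\cK$, because the event above is open.

For any $T'\ge0$ we have $\lambda^k_T=\lambda^k_{T+T'}P_{T'}$, and $P_{T'}$ acts continuously on probability measures. Passing to further subsequences, we see that every limit point of $(\lambda^k_T)_k$ lies in $\cL$. Sequences as in the theorem exist: the configuration ${\bf 0}_N$ of $N$ particles at the origin has $a({\bf 0}_N,N/\beta)=1$ and $n({\bf 0}_N,N/\beta)=N$. So by Lemma \ref{lem:unique}, $\cL$ consists of exactly one measure $\mu$, and $\lambda_T^k\to\mu$ for every $T$. The relation $\lambda_0^k=\lambda^k_TP_T$ now gives $\mu=\mu P_T$. The convergence of the processes follows from $\lambda_0^k\to\mu$ and Theorem \ref{thm:SDE} (ii).

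\vskip 0.2cm
\noindent(ii) The asymptotics follow from Lemma \ref{lem:unique} (i), and they show that $\mu(\mX_\infty)=1$. By Lemma \ref{lem:closure}, $X_1(t)>0$ for a.e.\ $t$. Invariance then gives $\mu(x_1>0)=1$.

\vskip 0.2cm
\noindent(iii) By (i), $\X^{{\bf 0}_N}(N/\beta+\cdot)$ converges to the stationary solution. It remains to recall two classical computations for $\X=\X^{{\bf 0}_N}$.

The generator is ${\cal A}=2w^{-1}\sum_i\partial_i\,x_iw\,\partial_i$, where $w=\prod_{i<j}|x_i-x_j|^\beta\prod_ix_i^{\kappa/2-1}$. It maps a homogeneous symmetric polynomial $P$ of degree $k\ge1$ to one of degree $k-1$. All moments are finite, since $\sum_iX_i$ is a squared Bessel process. By scaling, $\E P(\X(t))$ is proportional to $t^k$, so that $k\,\E P(\X(t))=t\,\E{\cal A}P(\X(t))$. Integration by parts shows that the density proportional to $we^{-\sum_ix_i/2t}$ satisfies the same recursion. It has exponential moments, so it is the law of $\X(t)$. Taking $t=N/\beta$ proves the first assertion.

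Let $\beta=2$. For $\Pi(z)=(-z)^N$ the fraction in (\ref{eqn:K}) equals $\sum_{k<N}(-v)^kz^{-k-1}$. Introduce the normalized Laguerre polynomials
$$
\ell_k(x)=\sum_{j=0}^k\frac{k!}{(k-j)!}\,\frac{(-x)^j}{j!\,\Gamma(j+\nu+1)} .
$$
They satisfy $e^{-z}f_\nu(xz)=\sum_k\ell_k(x)(-z)^k/k!$, and the moment formula for squared Bessel processes gives $\int_0^\infty v^kp(t,v|-y)dv=(2t)^k\Gamma(k+\nu+1)\ell_k(y/2t)$. So the first term of (\ref{eqn:K}) is
$$
\frac{x^\nu e^{-x/2s}}{(2s)^{\nu+1}}\sum_{k=0}^{N-1}\frac{\Gamma(k+\nu+1)}{k!}\Big(\frac ts\Big)^k\ell_k\Big(\frac x{2s}\Big)\ell_k\Big(\frac y{2t}\Big).
$$
Replace $(s,t)$ by $(N/2+s,N/2+t)$. We have $\Gamma(k+\nu+1)/k!\sim k^\nu$ and $|\ell_k(x)|\le f_\nu(k|x|)$, and $\ell_k(x/(N+2s))\to f_\nu(-ux)$ when $k/N\to u>0$. Hence the expression converges to
$$
x^\nu\int_0^1u^\nu e^{-2u(s-t)}f_\nu(-ux)f_\nu(-uy)\,du ,
$$
locally boundedly after division by $x^\nu$. Now use $J_\nu(2\sqrt z)=z^{\nu/2}f_\nu(-z)$ and Weber's integral
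$$
p(s-t,x|y)=\Big(\frac xy\Big)^{\nu/2}\int_0^\infty e^{-2u(s-t)}J_\nu(2\sqrt{ux})J_\nu(2\sqrt{uy})\,du,\qquad s>t .
$$
The limit of the kernel is $(x/y)^{\nu/2}\bK_{J_\nu}(s,x;t,y)$, and the factor $(x/y)^{\nu/2}$ cancels in determinants. The generating functions converge as in Section 4.2. \qed

\noindent{\it Proof of Theorem \ref{thm:SDE}} (iv). \,
If $\x\notin\mX$, then $S(u;\x^{[N]})\to\infty$ for every $u$. By (\ref{eqn:eta}), $\eta(\x^{[N]},t)\to\infty$, and hence both $a_N=a(\x^{[N]},t)$ and $n(\x^{[N]},t)$ diverge. By Theorem \ref{thm:Univ}, $a_N^2X_i^{\x^{[N]}}(t)$ converges in law to a finite random variable. So $X_i^{\x^{[N]}}(t)\to0$ in probability, and almost surely by monotonicity in $N$. \qed

\subsection{Proof of Theorem \ref{thm:Relax}}

\noindent(i) The function $\eta(\x,t)$ is defined for large $t$, is continuous, and increases to $\infty$. Since $N(\x)=\infty$, monotone convergence gives $n(\x,t)\to\infty$. So Theorem \ref{thm:Univ} applies.

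\vskip 0.2cm
\noindent(ii) Let $t_k\to\infty$ be such that $a(\x,t_k)\to a_*\in[0,\infty]$. We use (i) and Theorem \ref{thm:Univ} (ii). If $0<a_*<\infty$, the law of $\X^{\x}(t_k)$ converges to $a_*^{-2}\circ\mu$, and different values of $a_*$ give different limits. If $a_*=0$, then $X_1^{\x}(t_k)\to\infty$ in probability, and the limit is the empty configuration. If $a_*=\infty$, the number of particles in $[0,1]$ diverges in probability, and there is no limit in $\mM^+$.

Thus convergence in law holds if and only if $a(\x,t)=m(\eta(\x,t);\x)$ has a finite limit $a_*$. This means that $m(r;\x)\to a_*$ as $r\to\infty$. By Lemma \ref{lem:tauber}, it is equivalent to the existence of $\varrho=2a_*/\pi$. The convergence of the processes follows from Theorem \ref{thm:SDE} (ii).

\vskip 0.2cm
\noindent(iii) Mixtures of the measures $c\circ\mu$ are invariant by (\ref{eqn:scale}). The mixing measure is the law of $\lim_ix_i/(\pi i/2)^2$, so it is unique.

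Conversely, let $\lambda$ be invariant on $\mX_\infty$, and let $\X$ have initial law $\lambda$. Put $a_t=a(\X(0),t)$, with $a_t=1$ where this is not yet defined, and put $\Y_t=a_t^2\X(t)$. By (i), for bounded continuous $\Phi$,
\begin{equation}
\E\big[\Phi(\Y_t)\,\big|\,\X(0)\big]\to\int\Phi\,d\mu\quad\mbox{almost surely.}
\label{eqn:indep}
\end{equation}
Given $\eps>0$, choose $I$ with $\lambda(x_I>0)>1-\eps$. The law of $X_I(t)$ does not depend on $t$, and $a_t^2X_I(t)$ converges in law to a variable with values in $(0,\infty)$. Since $\eps$ is arbitrary, $a_t$ is tight in $(0,\infty)$ as $t\to\infty$. Take a sequence of times along which $a_t^{-2}$ converges in law to some $\omega$. As $a_t$ is a function of $\X(0)$, (\ref{eqn:indep}) shows that $(a_t^{-2},\Y_t)$ converges in law to $\omega\otimes\mu$. Since $\X(t)=a_t^{-2}\Y_t$ has law $\lambda$, we conclude that $\lambda=\int(c\circ\mu)\,\omega(dc)$. \qed

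\end{document}
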